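\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\loc}{\mathrm{loc}}

\title[Time-periodic solutions near monotone vortices]{The sharp threshold for time-periodic solutions\\ near monotone vortices in 2D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine in which norms a smooth, strictly decreasing radial vortex with a nondegenerate maximum can be approximated by non-radial time-periodic solutions of the nonlinear 2D Euler equation. Distances are measured in $L^1\cap C^s_\sigma$, where $s$ is the H\"older regularity and $\sigma$ is the rate of decay at infinity.

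If $\min\{s,\sigma\}<2$, every neighborhood of the vortex contains smooth non-radial rotating solutions with any prescribed symmetry $m\ge2$. In particular, this is true in $C^k$ and $H^k$ for every $k$. If $\min\{s,\sigma\}\ge2$, every solution that stays in a small neighborhood for all times is radial. For rotating solutions whose critical radius stays away from zero and infinity, the optimal spaces are $C^{1^-}$ and $H^{3/2}$, the latter endpoint included. This extends and sharpens a linear result of Castro and Lear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The vorticity $\omega$ of an ideal incompressible fluid filling the plane obeys
\begin{equation}\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad
u=\nabla^\perp\psi=\frac1{2\pi}\int_{\R^2}\frac{(x-z)^\perp}{|x-z|^2}\,\omega(z,t)\,dz,
\end{equation}
where $x^\perp=(-x_2,x_1)$ and $\Delta\psi=\omega$. All solutions in this paper are classical, $\omega\in C^1(\R^2\times\R)$. A radial function $\varpi(r)$ is a steady state, with angular velocity
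\[
\Omega(r)=\frac1{r^2}\int_0^r\varpi(r')\,r'\,dr',
\]
and the linearization of \eqref{euler} at $\varpi$ is
\begin{equation}\label{linear}
\pa_tw+\Omega\,\pa_\theta w-\frac{\pa_r\varpi}{r}\,\pa_\theta\Delta^{-1}w=0 .
\end{equation}

How close to a strictly decreasing vortex can a non-radial time-periodic flow be? Castro and Lear \cite{CL} studied this question for \eqref{linear} and $\varpi=(1+r^2)^{-1}$. For $m$ large and $\alpha<1$, they found Lipschitz non-increasing profiles, arbitrarily close to $\varpi$ in $C^\alpha$, around which \eqref{linear} has a rotating solution with $m$-fold symmetry.

Here we answer the question for the nonlinear equation \eqref{euler}, for a general class of vortices, and in the whole scale of weighted H\"older spaces. The threshold is not $C^1$. It lies at two derivatives and two powers of decay. From there on, no non-radial solution of any kind stays near the vortex for all times.

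\subsection{Motivation and background}

Around a strictly decreasing vortex, solutions of \eqref{linear} undergo inviscid damping, once the translation modes are removed. This was proved by Bedrossian, Coti Zelati and Vicol \cite{BCV}; see also \cite{IJ1}. The nonlinear counterpart is known near a point vortex \cite{IJ2}. Non-radial periodic solutions are the simplest obstruction to such a statement. It has long been understood in the physics literature that flattening the profile at the critical radius, where the fluid turns with the wave, can remove the damping \cite{BDL,BLY,TGB}. The theorem of \cite{CL} is a rigorous form of this mechanism and is the starting point of the present work.

Smooth rotating solutions of \eqref{euler} were constructed near vortex patches in \cite{CCG}, and with compactly supported velocity in \cite{EFR}. Garc\'ia, Hmidi and Mateu \cite{GHM} bifurcate from truncated monotone profiles. As observed in \cite{CL}, this gives rotating solutions near $(1+r^2)^{-1}$ in $L^\infty$, but they are discontinuous. In the opposite direction, a rotating solution with $\omega\in C^1\cap L^1\cap L^\infty$ is radial if its angular velocity lies outside $(\frac12\inf\omega,\frac12\sup\omega)$, by Fan, Wang, Xie and Zhan \cite{FWXZ}, following \cite{GPSY}.

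More is known for shear flows. Lin and Zeng \cite{LZ} showed that non-shear traveling waves exist near Couette flow in $H^s$ for $s<3/2$ and do not exist for $s>3/2$, at the level of the vorticity. In the infinite channel, Guo, Luo and Qin \cite{GLQ} identified the threshold $s=1+1/p$ in $W^{s,p}$. For Poiseuille flow, Drivas and Nualart \cite{DN} proved isolation from non-shear steady states in $C^1$ and its failure in $C^{1^-}$. These rigidity results concern flows that are steady in a moving frame. For general solutions, the creation of small scales has been proved for generic data \cite{DEJ,AS}. Theorem \ref{main}(ii) below gives less growth, but it applies to every non-radial solution.

Several ideas are borrowed. From \cite{LZ} we take the tuning of an eigenvalue by a narrow bump before bifurcating, and the compactness scheme of Section \ref{s:bulk}. The explicit solution \eqref{phi0} is classical. The virial functional of Section \ref{s:stay} is a nonlinear version of the positive commutators used for linear damping in \cite{GNRS}. Reducing a nonlinear Liouville theorem to a linear one is in the spirit of \cite{MM}.

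\subsection{Statement of the main results}

Let $\jb x=(1+|x|^2)^{1/2}$. For $s\ge0$ and $\sigma\in\R$ we set
\[
\|f\|_{C^s_\sigma}:=\sup_{z\in\R^2}\jb z^\sigma\big\|f(z+\jb z\,\cdot)\big\|_{C^s(B_{1/2})},\qquad
\|f\|_{s,\sigma}:=\|f\|_{L^1}+\|f\|_{C^s_\sigma}.
\]
For integer $s$, the first norm is equivalent to $\sum_{j\le s}\sup\jb x^{\sigma+j}|\nabla^jf|$. Fix $\kappa\ge2$. A radial function $\varpi$ is an \emph{admissible vortex} if
\[
\varpi\in C^s_\kappa\ \text{ for all }s,\qquad \pa_r\varpi<0\ \text{ for }r>0,\qquad \pa_r^2\varpi(0)<0 .
\]
Examples are $(1+r^2)^{-\kappa/2}$ and $e^{-r^2}$. The angular velocity $\Omega$ then decreases from $\lambda_*:=\varpi(0)/2$ to $0$. For $\lambda\in(0,\lambda_*)$, the \emph{critical radius} $r_\lambda$ is defined by $\Omega(r_\lambda)=\lambda$.

A \emph{rotating solution} with angular velocity $\lambda$ has the form $\omega(r,\theta-\lambda t)$. Equivalently,
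\begin{equation}\label{rot}
\nabla^\perp\big(\psi-\tfrac\lambda2|x|^2\big)\cdot\nabla\omega=0 .
\end{equation}
``Non-radial'' means not radial about any point. By an \emph{$m$-wave} we mean a non-radial rotating solution with $\lambda>0$ which is $C^\infty$, positive, $m$-fold symmetric, and non-increasing along every ray from the origin.

Our main result is the following dichotomy.

\begin{theorem}\label{main}
Let $\varpi$ be an admissible vortex, $s\ge0$ and $0\le\sigma\le\kappa$.
\begin{enumerate}
\item[(i)] If $\min\{s,\sigma\}<2$, then for all $m\ge2$ and $\e>0$ there is an $m$-wave $\omega$ with
\begin{equation}\label{close}
\sup_{t\in\R}\|\omega(t)-\varpi\|_{s,\sigma}\le\e .
\end{equation}
\item[(ii)] If $\min\{s,\sigma\}\ge2$, there is $\e>0$ such that every solution of \eqref{euler} satisfying \eqref{close} is stationary and radial about some point.
\end{enumerate}
\end{theorem}

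Part (i) comes from a more precise statement, in which the limiting angular velocity is prescribed.

\begin{theorem}\label{flex}
Let $\varpi$ be an admissible vortex, $m\ge2$ and $\lambda\in[0,\lambda_*]$. There are $m$-waves $\omega_j$, with angular velocities $\lambda_j\to\lambda$, such that $\omega_j-\varpi\to0$ in $L^1$ and in the following spaces.
\begin{enumerate}
\item[(a)] If $0<\lambda<\lambda_*$: in $H^{3/2}$ and in $C^s_\kappa$ for all $s<1$. Moreover $\|\nabla(\omega_j-\varpi)\|_{L^\infty}\to|\pa_r\varpi(r_\lambda)|$.
\item[(b)] If $\lambda=\lambda_*$: in $H^3$ and in $C^s_\kappa$ for all $s<2$.
\item[(c)] If $\lambda=0$: in $C^s_\sigma$ for all $s\ge0$ and $\sigma<2$, hence in $W^{k,p}$ for all $k$ and $1\le p\le\infty$.
\end{enumerate}
There are also smooth non-increasing radial profiles $\varpi_j$, converging to $\varpi$ in the same sense, around which \eqref{linear} has a nonzero smooth solution $W_j(r)\cos(m(\theta-\lambda_j't))$, with $\lambda_j'\to\lambda$.
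\end{theorem}

By Theorem \ref{main}(ii), the conditions $s<2$ in (b) and $\sigma<2$ in (c) cannot be relaxed. The exponents and the constant in (a) are optimal as well.

\begin{theorem}\label{bulk}
Let $\varpi$ be an admissible vortex. Let $\omega_j$ be non-radial rotating solutions with angular velocities $\lambda_j\to\lambda\in\R\setminus\{0,\lambda_*\}$, and assume that $\omega_j-\varpi\to0$ in $L^1\cap C^\alpha$ for some $\alpha\in(0,1)$. Then $0<\lambda<\lambda_*$, and
\[
\liminf_{j\to\infty}\|\nabla(\omega_j-\varpi)\|_{L^\infty}\ge|\pa_r\varpi(r_\lambda)|,\qquad
\|\omega_j-\varpi\|_{H^s}\to\infty\quad\text{for every }s>3/2 .
\]
\end{theorem}

For integrable $\varpi$, the assertion $0<\lambda<\lambda_*$ also follows from \cite{FWXZ}.

\begin{remark}
The last sentence of Theorem \ref{flex} contains the conclusion of \cite[Theorem 1.1]{CL}, with any $m\ge2$, with $C^\infty$ profiles, and with $C^\alpha$ replaced by any $C^k$. It is suggested in \cite{CL}, without proof, that small $m$, smoother profiles and other vortices could be treated. The critical radius used there tends to $1$, as in case (a). The stronger norms in (b) and (c) are reached by sending it to $0$ or to $\infty$.
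\end{remark}

\begin{remark}
Theorem \ref{main}(ii) assumes no symmetry and no particular time dependence. It excludes non-radial periodic, quasi-periodic and almost periodic solutions in the neighborhood. It does not prove nonlinear damping. It says that every non-radial solution is outside a fixed neighborhood of $\varpi$ at some positive or negative time.
\end{remark}

\begin{remark}
The condition $\pa_r^2\varpi(0)<0$ cannot be dropped from Theorem \ref{main}(ii); see Remark \ref{r:deg}.
\end{remark}

\section{Analyzing the Rayleigh equation}

\subsection{Logarithmic coordinates}

We work on the cylinder $(y,\theta)\in\R\times\T$, with $y=\log r$. Radial functions are regarded as functions of $y$, and a prime denotes $\pa_y$. Put $b:=-\varpi'$ and $\gamma:=-\Omega'$. Then
\begin{equation}\label{gamma}
\varpi=\int_y^\infty b,\qquad \gamma=2\Omega-\varpi=\int_{-\infty}^ye^{2(z-y)}b(z)\,dz,\qquad \Omega''+2\Omega'=-b .
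\end{equation}
A \emph{profile} is a positive, non-increasing radial function in $\bigcap_sC^s_\kappa$ with $b>0$ near $y=-\infty$. Every profile has $\gamma>0$. For an admissible vortex, we check in the Appendix that
\begin{gather}
\gamma\ge ce^{-2|y|},\qquad |\gamma'|\le C\gamma,\qquad q:=\frac{b+|b'|}\gamma\le C,\qquad \lim_{y\to+\infty}q=0,\label{facts}\\
\lim_{y\to-\infty}e^{-2y}(\lambda_*-\Omega,\ \gamma,\ b)=c_0\,(1,2,8),\qquad c_0>0 .\label{core}
\end{gather}

Inserting $\Delta^{-1}w=\phi(y)e^{ik(\theta-\lambda t)}$ in \eqref{linear} gives the Rayleigh equation
\begin{equation}\label{ray}
U(\phi''-k^2\phi)=(U''+2U')\phi,
\end{equation}
with $U=\Omega-\lambda$. For $k=1$ and any $U$, it has the solution
\begin{equation}\label{phi0}
\phi_0:=e^yU .
\end{equation}

We shall use a standard comparison principle. Suppose that $\phi''=Q\phi$ on a half-line, where $Q$ is bounded and $Q\ge\nu^2>0$, and that $\phi=o(e^{\nu|y|})$. Then $|\phi|+|\phi'|=O(e^{-\nu|y|})$. Indeed, $|\phi|''\ge\nu^2|\phi|$, so $|\phi|\le Ce^{-\nu|y|}+\epsilon e^{\nu|y|}$ for every $\epsilon>0$.

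\subsection{Absence of neutral modes}

The second and third choices of $U$ in the next lemma will arise as limits of the first.

\begin{lemma}\label{l:liouville}
Let $\varpi$ be admissible, and let $U$ be one of the functions $\Omega-\lambda$, $\mu-e^{2y}$ or $1$, where $\lambda,\mu\in\R$. Let $k\ge1$ be an integer, and let $\phi\in W^{2,1}_\loc(\R)$ solve \eqref{ray} a.e., with $|\phi|\le C(e^{-3y/4}+e^{7y/4})$. Then $\phi=0$ if $k\ge2$, and $\phi$ is a multiple of $e^yU$ if $k=1$.
\end{lemma}

\begin{proof}
We may take $\phi$ real. By \eqref{gamma}--\eqref{core}, at each end of the line $(U''+2U')/U$ tends to $0$ or to $8$, and $U'/U$ stays bounded. The comparison principle shows that $\phi,\phi'\to0$ as $y\to-\infty$ (take $\nu=7/8$). If $k\ge2$, the same holds as $y\to+\infty$ (take $\nu=15/8$).

The function $U$ has at most one zero $y_c$. This zero is simple, and $U''+2U'\ne0$ there. Since $\phi''$ is locally integrable, $\phi(y_c)=0$. As $\phi\in C^1$, the quotient $\xi:=\phi/\phi_0$ is continuous on $\R$. The Wronskian $\cW:=\phi'\phi_0-\phi\phi_0'$ is locally absolutely continuous and tends to $0$ at $-\infty$. Away from $y_c$,
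\[
\cW=\phi_0^2\xi',\qquad \cW'=(k^2-1)\phi_0^2\xi .
\]
If $k=1$, then $\cW=0$ and $\xi$ is constant. If $k\ge2$, the continuous function $\cW\xi=\phi\phi'-(1+U'/U)\phi^2$ tends to $0$ at both ends. Its derivative away from $y_c$ is $\phi_0^2(\xi'^2+(k^2-1)\xi^2)\ge0$. Hence $\xi=0$.
\end{proof}

\subsection{Creation of a neutral mode}

Suppose that a profile has $b=0$ near $y_0$. The potential
\[
V:=-\frac{b}{\Omega-\Omega(y_0)},
\]
extended by zero at $y_0$, is smooth and tends to $0$ at $\pm\infty$. It is nonpositive for $y<y_0$ and nonnegative for $y>y_0$. We call the profile \emph{$m$-neutral at $y_0$} if the bottom of the spectrum of $-\pa_y^2+V$ on $L^2(\R)$ is $-m^2$. In that case $-m^2$ is a simple eigenvalue. Its eigenfunction $\phi_m>0$ decays exponentially and solves \eqref{ray} with $k=m$ and $\lambda=\Omega(y_0)$.

The next lemma makes a plateau neutral by inserting a small step. Its constants do not depend on the profile or on $y_0$.

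\begin{lemma}\label{l:step}
Given $m\ge2$ and $0<\ell\le1$, there are $d\in(0,\ell/2)$ and $M>0$ with the following property. Let $\varpi_1$ be a profile with $b_1=0$ on $[y_0-\ell,y_0+\ell]$, and let
\begin{equation}\label{beta}
\beta\in C_c^\infty((0,d)),\qquad 0\le\beta\le1,\qquad \int_0^d\frac{\beta(t)}t\,dt\ge M .
\end{equation}
Put $\beta_\tau(t):=\tau\beta(t)+(1-\tau)\beta(-t)$. Then, for some $\tau\in[0,1]$, the profile defined by $b=b_1+\gamma_1(y_0)\beta_\tau(y-y_0)$ is $m$-neutral at $y_0$.
\end{lemma}

\begin{proof}
Since $2\coth2\ell>\coth\ell$, we can fix $d\in(0,\ell/2)$ with $2\coth(2\ell+4d)\ge\coth\ell$. Set
\[
M:=\max\{8\coth 2d,\ 16(2/\ell+m^2\ell)\}.
\]
Translate $y_0$ to $0$. The potential depends continuously on $\tau$ in $L^\infty$, so the bottom $E(\tau)$ of the spectrum is continuous. It suffices to prove $E(0)<-m^2$ and $E(1)\ge-4$.

For $|y|\le d$, \eqref{gamma} gives $\gamma(y)\le(e^{2d}+d)\gamma_1(0)\le4\gamma_1(0)$. Thus $|\Omega(y)-\Omega(0)|\le4\gamma_1(0)|y|$, and
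\[
\int_{-d}^d|V|\,dy\ge M/4 .
\]

If $\tau=0$, then $V\le0$ on $[-\ell,\ell]$. The function $\phi=(1-|y|/\ell)_+$ is at least $1/2$ on $[-d,d]$, so
\[
\int\phi'^2+(m^2+V)\phi^2<\frac2\ell+m^2\ell-\frac M{16}\le0 .
\]

Let $\tau=1$ and $\phi\in C_c^\infty(\R)$. For any positive $h$, expanding $(\phi'-\phi h'/h)^2\ge0$ gives
\[
\int_{y_1}^{y_2}\phi'^2+\frac{h''}h\phi^2\ \ge\ \Big[\frac{h'}h\phi^2\Big]_{y_1}^{y_2}.
\]
First take $h=e^y(\Omega-\Omega(0))$ on $(-\infty,-\ell]$. It satisfies $h''=(1+V)h$. On $[-\ell,0]$ we have $V=0$, so there $h$ is a multiple of $\sinh y$. Therefore
\[
\int_{-\infty}^{-\ell}\phi'^2+(1+V)\phi^2\ge-\coth\ell\;\phi(-\ell)^2 .
\]
Next let $t$ minimize $\phi^2$ on $[0,d]$, and take $h=\sinh(4d-2y)$ on $[-\ell,t]$:
\[
\int_{-\ell}^t\phi'^2+4\phi^2\ge2\coth(2\ell+4d)\,\phi(-\ell)^2-2\coth(2d)\,\phi(t)^2 .
\]
Finally, $V\ge0$ on $[-\ell,\infty)$ and $\int_0^dV\phi^2\ge\frac M4\phi(t)^2$. Adding the three bounds yields $\int\phi'^2+(4+V)\phi^2\ge0$.
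\end{proof}

\section{The perturbed profiles}

\begin{proposition}\label{p:profiles}
Let $\varpi$ be admissible, $m\ge2$ and $\lambda\in[0,\lambda_*]$. There are profiles $\varpi_j$, which are $m$-neutral at points $y_j$, such that $\Omega_j(y_j)\to\lambda$ and $\varpi_j\to\varpi$ in the sense of Theorem \ref{flex}.
\end{proposition}

One construction serves for the three cases. Choose $y_0=\log R$ and $\chi\in C_c^\infty((-1,1))$, with $0\le\chi\le1$ and $\chi=1$ on some interval $[-\ell,\ell]$. Apply Lemma \ref{l:step} to $b_1=(1-\chi(y-y_0))b$. The result is a profile $\bar\varpi$, $m$-neutral at $y_0$, with
\begin{equation}\label{recipe}
\bar b-b=-b\,\chi(y-y_0)+\gamma_1(y_0)\beta_\tau(y-y_0),\qquad 0<\gamma_1(y_0)\le\gamma(y_0).
\end{equation}
The difference $\bar\varpi-\varpi=\int_y^\infty(\bar b-b)$ vanishes for $r\ge eR$ and is constant for $r\le R/e$. Since $|\bar\Omega-\Omega|\le\frac12\|\bar\varpi-\varpi\|_{L^\infty}$, the convergence of the angular velocities will follow from that of the profiles.

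For the Sobolev endpoints we use the following bound, proved in the Appendix. If $s>0$ and the $g_k$ lie in a bounded subset of $C_c^\infty(\R^n)$, then
\begin{equation}\label{lac}
\Big\|\frac1N\sum_{k=N+1}^{2N}2^{k(n/2-s)}g_k(2^k\cdot)\Big\|_{H^s(\R^n)}\le CN^{-1/2}.
\end{equation}
Fix $\vartheta\in C_c^\infty((-1,1))$ with $0\le\vartheta\le1$ and $\vartheta=1$ near $0$. Put $\chi_N(t):=\frac1N\sum_{k=N+1}^{2N}\vartheta(2^kt)$.

\subsection{A fixed critical radius: case (a)}

Take $R=r_\lambda$ and $\chi=\chi_N$, and let $d,M$ be the corresponding constants of Lemma \ref{l:step}. Fix $0\le\eta\in C_c^\infty((1/2,1))$ with $\int\eta(t)\,dt/t=1$, and set
\[
\beta(t):=\frac ML\sum_{k=L+1}^{2L}\eta(2^kt),\qquad\text{where }2^{-L}<d\text{ and }\frac M{\sqrt L}\le\frac1N .
\]
The summands have disjoint supports, so $\|\beta\|_{L^\infty}\le C/N$, and \eqref{beta} holds for large $N$. By \eqref{lac}, both $\chi_N$ and $\beta$ tend to $0$ in $H^{1/2}(\R)$ as $N\to\infty$. Hence $\bar b-b\to0$ in $H^{1/2}(\R)$. The support of $\bar b-b$ shrinks to $y_0$, and
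\[
\|\nabla(\bar\varpi-\varpi)\|_{L^\infty}=\sup_ye^{-y}|\bar b-b|\longrightarrow e^{-y_0}b(y_0)=|\pa_r\varpi(r_\lambda)| .
\]
Thus $\bar\varpi-\varpi$ is supported in a fixed ball, tends to zero uniformly, and has bounded gradient. This gives convergence in $L^1$ and in $C^s_\kappa$ for $s<1$. The gradient is supported in a fixed annulus, where $(y,\theta)$ are smooth coordinates, so it tends to zero in $H^{1/2}(\R^2)$.

\subsection{The core: case (b)}

We first make the maximum almost degenerate. Define a profile $\varpi^N$ by $\varpi^N=\varpi$ for $r\ge1$ and
\[
\pa_r\varpi^N=\big(1-(1-\tfrac1N)\chi_N(r)\big)\pa_r\varpi .
\]
Then
\[
\varpi-\varpi^N=\frac{N-1}{N^2}\sum_{k=N+1}^{2N}4^{-k}g_k(2^kx),\qquad \nabla g_k(x)=\vartheta(|x|)\,2^k(\nabla\varpi)(2^{-k}x),
\]
with $g_k$ supported in $B_1$. The $g_k$ are bounded in $C_c^\infty$ because $\nabla\varpi(0)=0$. So $\varpi-\varpi^N\to0$ in $C^s$ for $s<2$, and also in $H^3$ by \eqref{lac}.

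Now apply \eqref{recipe} to $\varpi^N$. We take $\chi$ and $\beta$ independent of $N$, and $R$ so small that $\chi_N=1$ on $[0,eR]$. For $r\le eR$, the functions $b$ and $\gamma$ of $\varpi^N$ are those of $\varpi$ divided by $N$. They are $O(R^2/N)$, as are their $y$-derivatives. Therefore
\[
\bar\varpi-\varpi^N=N^{-1}R^2g(x/R),
\]
with $g$ in a bounded subset of $C_c^\infty(\R^2)$. This is $O(1/N)$ in $C^2\cap H^3$. All the differences are supported in a fixed ball, and $\Omega(y_0)\to\lambda_*$.

\begin{remark}\label{r:deg}
If $\pa_r^2\varpi(0)=0$, then $b$ and $\gamma$ are $O(r^4)$. Applying \eqref{recipe} directly gives $\bar\varpi-\varpi=R^4g(x/R)$. By Proposition \ref{p:bif} below, $m$-waves then approach $\varpi$ in $L^1\cap C^s_\kappa$ for all $s<4$.
\end{remark}

\subsection{The tail: case (c)}

Given $\epsilon>0$, fix $\chi$ with $\int\chi\le\epsilon$, and fix a function satisfying \eqref{beta}. For $y_0\ge1$, its rescaling by $t\mapsto y_0^2t$ still satisfies \eqref{beta}, and we use it as $\beta$ in \eqref{recipe}. Since $\kappa\ge2$, we have $|b^{(k)}|\le C_kR^{-2}$ for $|y-y_0|\le1$, and $\gamma(y_0)\le2\Omega(y_0)\le CR^{-2}y_0$. Consequently
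\[
\|\bar\varpi-\varpi\|_{L^\infty}\le CR^{-2}(\epsilon+y_0^{-1}),\qquad |\pa_y^k(\bar\varpi-\varpi)|\le C_{k,\epsilon}R^{-2}y_0^{2k}.
\]
It follows that, for $\sigma\ge0$,
\[
\|\bar\varpi-\varpi\|_{L^1}\le C(\epsilon+y_0^{-1}),\qquad \|\bar\varpi-\varpi\|_{C^k_\sigma}\le C_{k,\sigma,\epsilon}R^{\sigma-2}(\log R)^{2k}.
\]
Let $R\to\infty$ and then $\epsilon\to0$. A diagonal sequence completes the proof of Proposition \ref{p:profiles}.\qed

\section{From neutral modes to rotating solutions}

\begin{proposition}\label{p:bif}
Let $\varpi$ be a profile which is $m$-neutral at $y_0$, with $m\ge2$, and let $\lambda_0=\Omega(y_0)$. Then \eqref{linear} has a nonzero smooth solution $W(r)\cos(m(\theta-\lambda_0t))$. Moreover, for small $\tau\ne0$ there are $m$-waves $\omega^\tau$, with angular velocities $\lambda(\tau)\to\lambda_0$, such that $\|\omega^\tau-\varpi\|_{C^s_{\kappa+1}}\le C_s|\tau|$ for every $s$.
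\end{proposition}

We use the theorem of Crandall and Rabinowitz \cite{CR}. Let $X$ be a Banach space, and let $\mathcal F$ be a $C^2$ map from a neighborhood of $(\lambda_0,0)\in\R\times X$ to $X$, with $\mathcal F(\lambda,0)=0$. Put $L_\lambda=D_\phi\mathcal F(\lambda,0)$. Assume that $\ker L_{\lambda_0}$ is spanned by $\phi_*\neq0$, and that the range of $L_{\lambda_0}$ is closed, has codimension one, and does not contain $\pa_\lambda L_\lambda|_{\lambda_0}\phi_*$. Then $\mathcal F$ vanishes along a continuous curve $(\lambda(\tau),\tau\phi_*+o(\tau))$ with $\lambda(0)=\lambda_0$.

\subsection{The functional equation}

Write $\rho=|x|^2/2$ and $\varpi=F(\rho)$, and let $\rho_0=e^{2y_0}/2$. In this section, primes on $F$ and $P_\lambda$ denote $\pa_\rho$. The function $F$ is smooth on $[0,\infty)$, and we extend it smoothly to $\R$. The stream function of $\varpi$ in the rotating frame is $P_\lambda(\rho)$, where
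\[
P_\lambda(0)=0,\qquad P_\lambda'(\rho)=\frac12\int_0^1F(t\rho)\,dt-\lambda=\Omega-\lambda .
\]
For $\rho\ge0$ we have $|F^{(k)}|\le C_k(1+\rho)^{-\kappa/2-k}$ and $|P_\lambda^{(k+1)}|\le C_k(1+\rho)^{-k}$.

Fix $\delta>0$ so small that $F$ is constant on $[\rho_0-4\delta,\rho_0+4\delta]$ and that, for $\lambda$ near $\lambda_0$,
\[
P_\lambda'\ge c\ \text{ on }J_-=[-\delta,\rho_0-\delta],\qquad P_\lambda'\le-c\ \text{ on }J_+=[\rho_0+\delta,\infty).
\]
Let $\rho\ge0$, $|\rho-\rho_0|\ge2\delta$ and $|z|\le\epsilon_0(1+\rho)$, with $\epsilon_0$ small. There is a unique $S=S(\lambda,\rho,z)$, in the same interval $J_\pm$ as $\rho$, such that
\[
P_\lambda(S)=P_\lambda(\rho)+z,
\]
and $|S-\rho|\le|z|/c$. Define $G(\lambda,\rho,z):=F(S)-F(\rho)$. This vanishes for $2\delta\le|\rho-\rho_0|\le3\delta$, and we extend it by zero to $|\rho-\rho_0|<2\delta$. Then $G$ is smooth, and implicit differentiation gives
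\begin{equation}\label{symbol}
G(\lambda,\rho,0)=0,\qquad |\pa_\lambda^i\pa_\rho^j\pa_z^kG|\le C_{ijk}(1+\rho)^{-\kappa/2-j-k}.
\end{equation}

Let $X$ be the space of continuous functions on $\R^2$ that are even and $2\pi/m$-periodic in $\theta$, with finite norm $\sup\jb x^{-1/2}|\phi|$. Set
\[
\cN g(x):=\frac1{2\pi}\int_{\R^2}\log\frac{|x-z|}{|z|}\,g(z)\,dz,\qquad
\mathcal F(\lambda,\phi):=\phi-\cN\big[G(\lambda,\rho,\phi)\big].
\]
By \eqref{symbol}, the map $(\lambda,\phi)\mapsto G(\lambda,\rho,\phi)$ is smooth from a neighborhood of $(\lambda_0,0)$ into $C^0_3$. We have $\cN g(0)=0$ and $|\nabla\cN g|\le C\jb x^{-1}\|g\|_{C^0_3}$. So $\cN$ maps the symmetric elements of $C^0_3$ compactly into $X$.

\subsection{The linearized operator}

We find $L_\lambda\phi=\phi-\cN(Q_\lambda\phi)$, where $Q_\lambda=F'/P_\lambda'$ is taken to be zero on the plateau. Thus $L_{\lambda_0}$ is Fredholm of index zero. Note that $Q:=Q_{\lambda_0}=e^{-2y}V$ is smooth on $\R^2$.

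Suppose $L_{\lambda_0}\phi=0$. Then $\Delta\phi=Q\phi$, $\phi(0)=0$, and $\phi$ grows at most logarithmically. Its angular mean satisfies the Volterra equation
\[
\bar\phi(r)=\int_0^r\log(r/r')\,Q(r')\bar\phi(r')\,r'\,dr',
\]
and hence vanishes. For $k\ge1$, the coefficient of $\cos(km\theta)$ solves $-h''+Vh=-(km)^2h$, and it decays exponentially by the comparison principle. Since $-m^2$ is the lowest eigenvalue, $\phi$ is a multiple of
\[
\phi_*:=\phi_m(y)\cos m\theta .
\]
Conversely, $\phi_*$ tends to zero at the origin and at infinity, and it solves $\Delta\phi_*=Q\phi_*$ away from the origin. The singularity is removable, so $\phi_*$ is smooth. By Liouville's theorem, $\phi_*=\cN(Q\phi_*)$. Hence $\phi_*$ spans the kernel, and $w=(Q\phi_*)(r,\theta-\lambda_0t)$ is the announced solution of \eqref{linear}.

Let $\Lambda(\phi):=\int Q\phi_*\phi\,dx$. Since $Q\phi_*$ has zero mean on circles, Fubini's theorem gives $\Lambda(\cN g)=\int\phi_*g\,dx$. It follows that $\Lambda$ vanishes on the range of $L_{\lambda_0}$, whereas
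\[
\Lambda\big(\pa_\lambda L_\lambda|_{\lambda_0}\phi_*\big)=-\int_{\R^2}\frac{F'}{(P_{\lambda_0}')^2}\,\phi_*^2\,dx>0 .
\]
We obtain a curve of zeros of $\mathcal F$, with $\lambda=\lambda(\tau)$ and $\phi=\tau\phi_*+o(\tau)$.

\subsection{Properties of the solutions}

We have $\Delta\phi=G(\lambda,\rho,\phi)$ and $\|\phi\|_{C^{1/2}_{-1/2}}\le C|\tau|$. Suppose that $\|\phi\|_{C^s_{-1/2}}\le C_s|\tau|$ for some $s\in\frac12+\mathbb Z$, $s>0$. Writing $G=\phi\int_0^1\pa_zG(\lambda,\rho,t\phi)\,dt$ and using \eqref{symbol}, we get
\[
\|G(\lambda,\rho,\phi)\|_{C^s_{\kappa+3/2}}\le C_s|\tau| .
\]
Rescaled interior Schauder estimates then give $\|\phi\|_{C^{s+2}_{-1/2}}\le C_s|\tau|$. By induction, $\omega^\tau:=\varpi+G(\lambda,\rho,\phi)$ is smooth and satisfies the stated bounds.

The stream function of $\omega^\tau$ in the rotating frame is $P_\lambda(\rho)+\phi$. Where $|\rho-\rho_0|>2\delta$, it equals $P_\lambda(S)$ and $\omega^\tau=F(S)$. Where $|\rho-\rho_0|<3\delta$, $\omega^\tau$ is constant. This proves \eqref{rot}.

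By symmetry $\nabla\phi(0)=0$, so $|\pa_r\phi|\le C|\tau|r$. The identity $P_\lambda'(S)\pa_rS=rP_\lambda'(\rho)+\pa_r\phi$ then shows that $\pa_rS>0$ for $r>0$ and $\tau$ small. Since $S=0$ at the origin, $\omega^\tau$ is positive and non-increasing along rays. It is not radial about the origin, because $\phi$ is not. A nonzero decaying function has at most one center of radial symmetry, so the $m$-fold symmetry excludes any other center. Proposition \ref{p:bif} is proved.\qed

\section{Estimates for solutions that stay near the vortex}\label{s:stay}

In this section $\varpi$ is admissible, and $\omega$ is a solution with $\sup_t\|\omega(t)-\varpi\|_{2,2}\le\delta$, where $\delta$ is small. Constants do not depend on $\delta$ or $t$. We show that a bounded functional increases at a rate comparable to the squared norm of $\pa_\theta\omega$, up to finitely many Fourier modes. Those modes are then controlled by Lemma \ref{l:liouville}.

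\subsection{The moving frame}

Fix $0\le\zeta\in C_c^\infty(\R)$, $\zeta\not\equiv0$, and consider the map
\[
z\mapsto\int_{\R^2}\omega(x+z,t)\,\zeta(\log|x|)\,\frac x{|x|^3}\,dx .
\]
With $\varpi$ in place of $\omega$, it vanishes at $z=0$ and has the invertible differential $-\pi(\int\zeta be^{-y}dy)I$. By the implicit function theorem, it has a zero $x_0(t)=O(\delta)$ which is $C^1$ in $t$, with $\dot x_0$ bounded. Replace $\omega$ by $\omega(x+x_0(t),t)$. It is now transported by $\nabla^\perp\Psi=u-\dot x_0$, where $\Delta\Psi=\omega$, and $\nabla_x\Psi$ and $\nabla^2_x\Psi$ are bounded.

Put $f:=\omega-\varpi$ and $w:=\omega_\theta$. After multiplying $\delta$ by a constant, we have $\|f\|_{2,2}\le\delta$ and $|\nabla_xf|,|\nabla_x^2f|\le\delta$. We write $h_k$ for the Fourier coefficients of $h$ in $\theta$, and $h_{\ne}:=h-h_0$. The choice of frame means that
\begin{equation}\label{orth}
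\int\zeta f_1\,dy=0\qquad\text{for all }t .
\end{equation}

On the cylinder, the equation reads
\begin{equation}\label{cyl}
\omega_t+Aw-B\omega_y=0,\qquad A:=e^{-2y}\Psi_y,\qquad B:=e^{-2y}\Psi_\theta .
\end{equation}
Let $\Phi:=e^{-2y}\Psi_{\ne}$. Then $B=\Phi_\theta$, $A_{\ne}=\Phi_y+2\Phi$, and
\[
f_k=\Phi_k''+4\Phi_k'+(4-k^2)\Phi_k\qquad(k\ne0).
\]
The angular mean of $A$ is $\Omega+\int_{-\infty}^ye^{2(z-y)}f_0\,dz$. We write it as $\Omega+\varsigma(t)+Z$, where $\varsigma(t)=\frac12f|_{x=0}$ and $Z\to0$ as $y\to-\infty$. Then
\[
Z'=\int_{-\infty}^ye^{2(z-y)}f_0'\,dz=f_0-2e^{-2y}\int_{-\infty}^ye^{2z}f_0\,dz .
\]
The linear part of $f$ at the origin has zero mean on circles, so $|f_0'|\le C\delta e^{2y}$. Use this in the first formula, and use $\|f\|_{0,2}\le\delta$ in the second. We obtain
\begin{equation}\label{Z}
|Z'|\le C\delta e^{-2|y|}\le C\delta\gamma,\qquad |Z|\le C\delta e^{2y}.
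\end{equation}
Equation \eqref{cyl} becomes
\begin{equation}\label{feq}
f_t+(\Omega+\varsigma(t))f_\theta+b\,\Phi_\theta=N:=-Zw-A_{\ne}w+Bf_y .
\end{equation}

We use the weight and the norms
\[
\Theta(y):=\frac{e^{5y/2}}{1+e^{2y}},\qquad \|h\|:=\|\Theta h\|_{L^2(dy\,d\theta)},\qquad \|h\|_*^2:=\sum_{i+j\le2}\|\pa_y^i\pa_\theta^jh\|^2 .
\]
The norm $\|h\|_I$ is $\|h\|$ restricted to $y\in I$. Note that $\|w\|$ and $\|e^{-2y}f_{\ne}\|$ are bounded in time.

\subsection{The stream function and the nonlinear terms}

\begin{lemma}\label{l:ell}
We have $\|\Phi\|_*+\|\Phi_\theta\|_*\le C\|w\|$.
\end{lemma}

\begin{proof}
For $k\ge1$ we have $\Psi_k''-k^2\Psi_k=h_k:=e^{2y}f_k$, where $h_k$ is bounded and $|\Psi_k|\le Ce^y$. Hence, for some $\alpha=\alpha(t)\in\mathbb C$,
\begin{align*}
\Psi_k&=-\frac1{2k}\int_\R e^{-k|y-z|}h_k(z)\,dz\qquad(k\ge2),\\
\Psi_1&=\alpha e^y+\frac12\int_0^ye^{y-z}h_1(z)\,dz-\frac12\int_{-\infty}^ye^{z-y}h_1(z)\,dz .
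\end{align*}
The weight $e^{-2y}\Theta$ has logarithmic derivative in $(-\frac32,\frac12)$. It is comparable to $e^{y/2}$ for $y\le0$ and to $e^{-3y/2}$ for $y\ge0$. After conjugation by this weight, the kernels above are bounded by $k^{-1}e^{-(k-3/2)|y-z|}$ for $k\ge2$, and by $Ce^{-|y-z|/2}$ for $k=1$. Young's inequality gives
\[
k^2\|\Phi_k\|\le C\|f_k\|\quad(k\ge2),\qquad \|\Phi_1-\alpha e^{-y}\|\le C\|f_1\| .
\]
Also $\|e^{-y}\|<\infty$. The differential equation and interpolation control the $y$-derivatives, so
\[
\|\Phi\|_*+\|\Phi_\theta\|_*\le C(\|w\|+|\alpha|).
\]
Now integrate the first Fourier coefficient of \eqref{feq} against $\zeta$. The time derivative drops out by \eqref{orth}, and we get $|\int\zeta b\Phi_1|\le C\|w\|+C\delta\|\Phi\|_*$. Since $\int\zeta be^{-y}>0$, this gives $|\alpha|\le C\|w\|+C\delta|\alpha|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:nl}
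Let $D:=|f_\theta|+|f_y|+|f_{yy}|$. Then $\|wD/\gamma\|+\|e^{-2y}N\|\le C\delta\|w\|$.
\end{lemma}

\begin{proof}
Let $r_1:=|\nabla_xf(0)|/\delta\le1$. Taylor's formula gives $D\le C\delta r(r+r_1)$, and we also have $D\le C\delta r^{-2}$. For $r\ge r_1$ it follows that $D\le C\delta e^{-2|y|}$. In that region the claim follows from \eqref{facts}, \eqref{Z} and Lemma \ref{l:ell}. The term $Zw$ is handled everywhere by \eqref{Z}.

It remains to consider $r<r_1$, where $\Theta\simeq r^{5/2}$. Integrating the bound $|w-\nabla_xf(0)\cdot x^\perp|\le\delta r^2$ over $r\le r_1/2$, we find
\begin{equation}\label{lower}
\|w\|\ge c\,\delta r_1^{9/2}.
\end{equation}
For $r<r_1$ we have $|w|D/\gamma\le C\delta^2r_1^2$. The norm of this constant over that region is at most $C\delta^2r_1^{9/2}\le C\delta\|w\|$.

Next, $\Delta\Psi_{\ne}=f_{\ne}$, and $|f_{\ne}|\le C\delta r_1^2$ in $B_{2r_1}$. The interior gradient estimate, Lemma \ref{l:ell} and \eqref{lower} give
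\[
\sup_{B_{r_1}}|\nabla_x\Psi_{\ne}|\le C\delta r_1^3+Cr_1^{-2}\|\Psi_{\ne}\|_{L^2(B_{2r_1})}\le C\delta r_1^3+Cr_1^{-3/2}\|\Phi\|\le Cr_1^{-3/2}\|w\| .
\]
Since $|A_{\ne}|+|B|\le2|\nabla_x\Psi_{\ne}|/r$, we deduce that
\[
e^{-2y}|A_{\ne}w-Bf_y|\le C\delta r_1^{-1/2}r^{-2}\|w\|\qquad(r<r_1).
\]
The norm of $r^{-2}$ over $r<r_1$ is at most $Cr_1^{1/2}$, which concludes the proof.
\end{proof}

\subsection{The virial inequality}

Let $a:=\Theta^2/\gamma$. By \eqref{facts}, $a\le Ce^{3y}$ and $|a'|\le Ca$. Define
\[
\cA(t):=\int a\,\omega_\theta\,\omega_y\,dy\,d\theta .
\]
Since $|\omega_\theta|+|\omega_y|\le C\min\{e^y,e^{-2y}\}$, the integrand is $O(e^{-|y|})$. Therefore
\begin{equation}\label{Abound}
|\cA|\le C,\qquad |\cA|\le C_L\|w\|+Ce^{-L}\quad\text{for every }L>0 .
\end{equation}

\begin{lemma}\label{l:virial}
There are integers $K,Y$ and a constant $C_1$ such that, for a.e.\ $t$,
\[
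\frac{d\cA}{dt}\ge\frac14\|w\|^2-C_1\sum_{k=1}^K\|\Phi_k\|_{(-\infty,Y)}^2 .
\]
\end{lemma}

\begin{proof}
We show in the Appendix that $\cA$ is Lipschitz and that
\begin{equation}\label{virial}
\frac{d\cA}{dt}=\int\Big(-aA_yw^2+w\big[2a(B\omega_y)_y+a'B\omega_y\big]\Big)\,dy\,d\theta .
\end{equation}
Insert $-A_y=\gamma-Z'-\pa_yA_{\ne}$ and $\omega_y=-b+f_y$. The term containing $\gamma$ equals $\|w\|^2$. The term containing $Z'$ is at most $C\delta\|w\|^2$ in absolute value, by \eqref{Z}. The terms containing $\pa_yA_{\ne}$, $f_y$ or $f_{yy}$ are bounded by
\[
C\|wD/\gamma\|\,\|\Phi\|_*\le C\delta\|w\|^2 .
\]
The terms containing $b$ or $b'$ are bounded by $C\|w\|(\|qB\|+\|qB_y\|)$. Hence
\[
\frac{d\cA}{dt}\ge\frac12\|w\|^2-C\|qB\|^2-C\|qB_y\|^2 .
\]
Recall that $\|B\|_*\le C\|w\|$ and that $q\to0$ at $+\infty$. Fix $Y$ so large that the region $y>Y$ contributes at most $\frac18\|w\|^2$ to the last two terms. On $I=(-\infty,Y)$ we use that $q$ is bounded, together with
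\[
\|B_y\|_I^2\le\epsilon\|B_{yy}\|^2+C_\epsilon\|B\|_I^2,\qquad
\|B\|_I^2\le K^{-2}\|B_\theta\|^2+CK^2\sum_{k=1}^K\|\Phi_k\|_I^2 .
\]
The first inequality is interpolation on unit intervals. Choose $\epsilon$ small and then $K$ large.
\end{proof}

\subsection{The low modes}

The following estimate concerns functions of $y$ only. It is uniform in $\lambda$, including at the endpoints of the range of $\Omega$.

\begin{lemma}\label{l:res}
Let $k\ge1$, $Y\in\mathbb Z$ and $\epsilon>0$. There is $C_\epsilon$ with the following property. Let $\lambda\in\R$ and $\|\Phi\|_*<\infty$, and put
\[
g:=\Phi''+4\Phi'+(4-k^2)\Phi,\qquad E:=(\Omega-\lambda)g+b\Phi .
\]
If $k=1$, assume also that $\int\zeta g=0$. Then
\[
\|\Phi\|^2_{(-\infty,Y)}\le\epsilon\|\Phi\|_*^2+C_\epsilon\|e^{-2y}E\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathsf e_n:=e^{-|y-n|/4}$. Since $\sum_n\mathsf e_n^2\le C$, it suffices to prove, uniformly for integers $n<Y$, that
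\[
\|\Phi\|^2_{(n,n+1)}\le\epsilon\sum_{i\le2}\|\mathsf e_n\Phi^{(i)}\|^2+C_\epsilon\|\mathsf e_ne^{-2y}E\|^2 .
\]
If this fails, there are sequences $n_j,\lambda_j,\Phi_j$ with
\[
\|\Phi_j\|_{(n_j,n_j+1)}=1,\qquad \sum_{i\le2}\|\mathsf e_{n_j}\Phi_j^{(i)}\|^2\le\frac1\epsilon,\qquad \|\mathsf e_{n_j}e^{-2y}E_j\|\to0 .
\]
We pass to subsequences freely and distinguish two cases.

\emph{Case 1: $n_j$ is constant.} The functions $\phi_j:=e^{2y}\Phi_j$ converge weakly in $H^2_\loc$, and locally uniformly, to some $\phi\ne0$. The weighted bound gives $|\phi|\le C(e^{-3y/4}+e^{7y/4})$. Moreover,
\[
(\Omega-\lambda_j)(\phi_j''-k^2\phi_j)+b\phi_j\to0\quad\text{in }L^2_\loc .
\]
So $\phi$ solves \eqref{ray}, with $U=\Omega-\lambda$ if $\lambda_j\to\lambda$, and with $U=1$ if $|\lambda_j|\to\infty$. By Lemma \ref{l:liouville}, $k=1$ and $\phi=\alpha e^yU$ with $\alpha\ne0$. In the first alternative $g_j\rightharpoonup-\alpha e^{-y}b$, which contradicts $\int\zeta g_j=0$. In the second alternative $g_j\rightharpoonup0$, and we reach the contradiction
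\[
0=\lim\int\zeta E_j=\lim\int\zeta(\Omega g_j+b\Phi_j)=\alpha\int\zeta be^{-y}.
\]

\emph{Case 2: $n_j\to-\infty$.} Set $\phi_j(y):=e^{5n_j/2}e^{2y}\Phi_j(y+n_j)$. As before, $\phi_j\rightharpoonup\phi\ne0$ in $H^2_\loc$, and now $|\phi|\le Ce^{-y/2+|y|/4}$. We have
\[
e^{-2n_j}\big[(\Omega(y+n_j)-\lambda_j)(\phi_j''-k^2\phi_j)+b(y+n_j)\phi_j\big]\to0\quad\text{in }L^2_\loc .
\]
Let $\mu_j:=e^{-2n_j}(\lambda_*-\lambda_j)/c_0$. By \eqref{core}, the two coefficients are $c_0(\mu_j-e^{2y})+o(1)$ and $8c_0e^{2y}+o(1)$, locally uniformly. So $\phi$ solves \eqref{ray}, with $U=\mu-e^{2y}$ if $\mu_j\to\mu$, and with $U=1$ if $|\mu_j|\to\infty$. By Lemma \ref{l:liouville}, $\phi$ is a nonzero multiple of $e^yU$. This is impossible, since $\phi\to0$ at $+\infty$.
\end{proof}

\section{Rotating solutions with a fixed critical radius}\label{s:bulk}

Here we prove Theorem \ref{bulk}, arguing by contradiction.

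\subsection{Normalization}

Let $\Psi_j=\psi_j-\lambda_j|x|^2/2$, and let $\Psi$ be the corresponding function for $\varpi$ and $\lambda$. The convergence in $L^1\cap C^\alpha$ implies that $\nabla^2(\Psi_j-\Psi)\to0$ uniformly and that $\nabla\Psi_j(0)\to0$. Since $\nabla^2\Psi(0)=(\lambda_*-\lambda)I$ is invertible, $\Psi_j$ has a critical point $x_j\to0$. We translate $x_j$ to the origin. This affects neither the convergence of $\omega_j$ nor the conclusions.

Set $U_j:=\pa_r\Psi_j/r$ and $v_j:=\pa_\theta\Psi_j$. Then $U_j\to\Omega-\lambda$ and $\pa_yU_j\to-\gamma$, uniformly on the cylinder. Also $v_j\not\equiv0$, because $\omega_j$ is non-radial. In the rest of this section $\Delta=\pa_y^2+\pa_\theta^2$. As $\Delta v_j=e^{2y}\pa_\theta\omega_j$, equation \eqref{rot} becomes
\begin{equation}\label{veq}
U_j\,\Delta v_j=v_j\,\pa_y\omega_j .
\end{equation}

Suppose that the theorem fails. Along a subsequence, one of the following holds. In the last two cases, $0<\lambda<\lambda_*$ and $\Sigma=I\times\T$ is a fixed band around $y=\log r_\lambda$.
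\begin{enumerate}
\item $\lambda\notin[0,\lambda_*]$.
\item $\pa_y\omega_j$ is uniformly bounded on $\Sigma$ and does not vanish there.
\item $\pa_y\omega_j$ is bounded in $H^{s-1}(\Sigma)$, for some $s>3/2$.
\end{enumerate}
Fix $\nu\in(0,1/3)$, with $\nu<s-3/2$ in case (3). In that case $\pa_y\omega_j$ is bounded in $L^2(\T;C^\nu(I))$, by the one-dimensional Sobolev embedding. Define $p\in(2,4)$ by $1-2/p=3\nu/2$, and choose $p_1\in(1,2)$ with
\[
1-\nu<\frac1{p_1}<\frac12+\frac1p .
\]
On bounded bands, the embeddings $W^{1,p}\subset C^\nu$ and $L^{p_1}\subset W^{-1,p}$ are compact.

\subsection{The critical layer}

Consider cases (2) and (3). For large $j$ we have $\pa_yU_j\le-c$ on $\Sigma$. Thus $U_j(\cdot,\theta)$ has a unique zero $y_j(\theta)\in I$, and $|U_j|\ge c|y-y_j(\theta)|$. By \eqref{veq}, the product $v_j\pa_y\omega_j$ vanishes at $y_j(\theta)$. In case (2), $v_j$ itself vanishes there. In both cases we get
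\[
|\Delta v_j|\le H_j(\theta)\,\|v_j\|_{C^\nu(\Sigma)}\,|y-y_j(\theta)|^{\nu-1}\quad\text{on }\Sigma,
\]
with $H_j$ bounded in $L^2(\T)$. Since $p_1(1-\nu)<1$ and $p_1<2$,
\begin{equation}\label{layer}
\|\Delta v_j\|_{L^{p_1}(\Sigma)}\le C\|v_j\|_{C^\nu(\Sigma)} .
\end{equation}

\subsection{Passage to the limit}

Let $\Sigma_n=(n,n+1)\times\T$ and
\[
M_j:=\sup_{n\in\mathbb Z}e^{-3n/2}\|v_j\|_{W^{1,p}(\Sigma_n)}>0 .
\]
This number is finite. Indeed, for $n\le0$ the norm on $\Sigma_n$ is $O(e^{2n})$, because $\nabla\Psi_j(0)=0$. For $n\ge0$ it is $O(e^{(2-2/p)n})$, and $p<4$. Here we use that the Newtonian potential of $\omega_j-\varpi$ has bounded gradient and, by the Calder\'on--Zygmund inequality, Hessian in $L^p(\R^2)$.

Choose $n_j$ at which at least half of the supremum is attained. Along a subsequence, either $n_j$ is constant, and we put $t_j=0$, or $n_j\to\pm\infty$, and we put $t_j=n_j$. The functions
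\[
\tilde v_j:=M_j^{-1}e^{-3t_j/2}\,v_j(\cdot+t_j,\cdot)
\]
converge along a subsequence, weakly in $W^{1,p}_\loc$ and strongly in $C^\nu_\loc$, to some $v$. The limit has zero angular mean and satisfies $|v|\le Ce^{3y/2}$.

Let $\tilde U_j$ and $\tilde\omega_j$ denote the translates of $U_j$ and $\omega_j$. Let $\bar\omega$ be the limit of $\varpi(\cdot+t_j)$, which is either $\varpi$ or a constant. Then $e_j:=\tilde\omega_j-\bar\omega\to0$ locally uniformly. Since $\lambda\notin\{0,\lambda_*\}$, we have $|\tilde U_j|\ge c$ on compact sets, provided that these avoid the critical circle when $t_j=0$. On such sets,
\[
\Delta\tilde v_j=\frac{\bar\omega'\tilde v_j}{\tilde U_j}+\pa_y\Big(e_j\frac{\tilde v_j}{\tilde U_j}\Big)-e_j\,\pa_y\Big(\frac{\tilde v_j}{\tilde U_j}\Big).
\]
The first term converges uniformly, and the other two tend to zero in $W^{-1,p}$. Near the critical circle we use \eqref{layer} instead. It follows that $\Delta\tilde v_j$ converges strongly in $W^{-1,p}_\loc$, and that $\Delta v\in L^{p_1}_\loc$. Interior $W^{1,p}$ estimates now give $\tilde v_j\to v$ strongly in $W^{1,p}_\loc$. Hence $v\ne0$.

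On the other hand, each Fourier coefficient $v_k$ with $k\ge1$ lies in $W^{2,1}_\loc$ and solves \eqref{ray}. Here $U=\Omega-\lambda$ if $t_j=0$, and $U=1$ otherwise. By Lemma \ref{l:liouville}, $v_k=0$ for $k\ge2$ and $v_1=\alpha_1e^yU$. As $U(-\infty)\ne0$, the bound $|v|\le Ce^{3y/2}$ forces $\alpha_1=0$. So $v=0$, a contradiction. Theorem \ref{bulk} is proved.\qed

\section{Proof of the main theorem}

\subsection{Theorem \ref{flex} and Theorem \ref{main}(i)}

Take the profiles $\varpi_j$ of Proposition \ref{p:profiles}. Proposition \ref{p:bif} provides the solutions of \eqref{linear}. It also provides $m$-waves $\omega_j$ with
\[
\|\omega_j-\varpi_j\|_{C^j_{\kappa+1}}+|\lambda_j-\Omega_j(y_j)|\le1/j .
\]
Since $\kappa+1>2$, these norms eventually control every norm in Theorem \ref{flex}, which is therefore proved. The norms $\|\cdot\|_{s,\sigma}$ are invariant under rotations. So Theorem \ref{main}(i) follows from case (b) when $s<2$, and from case (c) when $\sigma<2$.

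\subsection{Theorem \ref{main}(ii)}

It suffices to treat $s=\sigma=2$, in the setting of Section \ref{s:stay}. Let $\chi\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$, and put $\chi_T(t)=\chi(t/T)$. For $1\le k\le K$, define
\[
(\tilde f,\tilde\Phi):=\chi_T(t)\,e^{ik\int_0^t\varsigma}\,(f_k,\Phi_k).
\]
By \eqref{feq},
\[
\pa_t\tilde f+ik(\Omega\tilde f+b\tilde\Phi)=e^{ik\int_0^t\varsigma}\,(\chi_TN_k+\dot\chi_Tf_k).
\]
Take the Fourier transform in time. At the frequency $-k\lambda$, the left-hand side becomes $ikE$, where $E$ is as in Lemma \ref{l:res}. The constraint for $k=1$ holds by \eqref{orth}. We apply that lemma at each frequency, and then use Plancherel's theorem and Lemmas \ref{l:ell} and \ref{l:nl}:
\[
\int\chi_T^2\|\Phi_k\|^2_{(-\infty,Y)}\,dt\le(C\epsilon+C_\epsilon\delta^2)\int\chi_T^2\|w\|^2\,dt+\frac{C_\epsilon}T .
\]
Fix $\epsilon$, and then $\delta$, so small that $C_1K(C\epsilon+C_\epsilon\delta^2)\le1/8$ for these finitely many $k$. Multiply the inequality of Lemma \ref{l:virial} by $\chi_T^2$ and integrate by parts in time. This gives
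\begin{equation}\label{final}
\frac18\int\chi_T^2\|w\|^2\,dt\le\frac CT\int_{-2T}^{2T}|\cA|\,dt+\frac CT .
\end{equation}

Since $\cA$ is bounded, letting $T\to\infty$ shows that $\int_\R\|w\|^2\,dt<\infty$. Hence $\frac1T\int_{-2T}^{2T}\|w\|\,dt\to0$. Now insert the second bound of \eqref{Abound} in \eqref{final} and let $T\to\infty$ again. We obtain
\[
\int_\R\|w\|^2\,dt\le Ce^{-L}\qquad\text{for every }L>0 .
\]
Thus $w\equiv0$. In the original frame, $\omega(t)$ is radial about $x_0(t)$ for every $t$. Then $u\cdot\nabla\omega=0$, and the solution is stationary.\qed

\section*{Appendix}

We collect three elementary computations used above.

\subsection*{Proof of \eqref{facts} and \eqref{core}}
Near the origin, $\varpi=\varpi(0)-4c_0r^2+O(r^4)$, with $c_0=-\pa_r^2\varpi(0)/8$. This gives \eqref{core}, and also $b'=O(e^{2y})$. The function $e^{2y}\gamma=\int_{-\infty}^ye^{2z}b\,dz$ is positive and increasing, so $\gamma\ge ce^{-2|y|}$.

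Since $\kappa\ge2$, the function $e^{2y}b$ and all its derivatives are bounded. If $\int e^{2z}b\,dz=\infty$, it follows at once that $q\to0$ at $+\infty$. Otherwise $e^{2y}b$ is integrable and has bounded derivatives. It then tends to zero together with its first derivative, and again $q\to0$. Hence $q$ is bounded, and $|\gamma'|=|b-2\gamma|\le C\gamma$.

\subsection*{Proof of \eqref{lac}}
Let $F_k=2^{k(n/2-s)}g_k(2^k\cdot)$. By scaling, $\|F_k\|_{H^{2s}}\le C2^{ks}$ and $\|F_k\|_{L^2}\le C2^{-ks}$. For $k\le l$,
\[
|\langle F_k,F_l\rangle_{H^s}|\le\|F_k\|_{H^{2s}}\|F_l\|_{L^2}\le C2^{-s(l-k)} .
\]
Summing over $N<k,l\le2N$ gives $\|\sum F_k\|_{H^s}^2\le CN$.

\subsection*{Proof of \eqref{virial}}
The first and second derivatives of $\omega$ in $(y,\theta)$ are $O(\min\{e^y,e^{-2y}\})$. The functions $A$, $B$ and their first derivatives are $O(1+e^{-y})$, and $a+|a'|=O(e^{3y})$. By \eqref{cyl}, $\omega_t$ is $C^1$ in space. All the integrands and boundary terms below are therefore $O(e^{-|y|})$, uniformly in time. So $\cA$ is Lipschitz, and for a.e.\ $t$,
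\begin{align*}
\frac{d\cA}{dt}&=\int a(\omega_{t\theta}\,\omega_y+w\,\omega_{ty})=-\int\omega_t\,(2aw_y+a'w)\\
&=\int A\,(aw^2)_y-\int B\omega_y\,(2aw_y+a'w)\\
&=-\int aA_yw^2+\int w\big[2a(B\omega_y)_y+a'B\omega_y\big].
\end{align*}

\end{document}
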